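\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\TT}{\mathsf{T}}
\DeclareMathOperator{\tw}{tw}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Snowflakes of nilpotent groups]{Snowflakes of nilpotent groups: the optimal Euclidean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\X,d)$ be a Carnot group of homogeneous dimension $Q$, or an infinite finitely generated group of polynomial growth of degree $Q$. For $\theta\in(0,1)$, we prove that $(\X,d^\theta)$ has a bi-Lipschitz embedding in $\R^N$ if and only if $N>Q/\theta$. As $\theta\to1$, the optimal distortion $(1-\theta)^{-1/2}$ of the nonabelian case is attained already in $\R^{Q+1}$, which for the Heisenberg group is $\R^5$. Tao and Ryoo obtained this distortion for Carnot groups in large dimensions. The proof is a Nash--Kuiper iteration, organized in stages as in Lewicka's work on the Monge--Amp\`ere system.
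\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the least dimension $N$ in Assouad's embedding problem. Given a metric space $(\X,d)$ and $\theta\in(0,1)$, one seeks a map satisfying
\begin{equation}\label{emb}
\begin{split}
& d(p,q)^\theta\le |f(p)-f(q)|\le D\,d(p,q)^\theta\quad\mbox{for all } p,q\in\X,\\
& \mbox{where } f:\X\to\R^N.
\end{split}
\end{equation}
The constant $D$ is called the distortion. Assouad \cite{A} solved (\ref{emb}) for every doubling space, with $N$ depending on $\theta$ and on the doubling constant. Naor and Neiman \cite{NN} made $N$ independent of $\theta\in(1/2,1)$. The basic examples for which $\theta=1$ is impossible are the nonabelian Carnot groups \cite{P3,S}. For the Heisenberg group, Tao \cite{T} used a Nash--Moser scheme to obtain $D\le C(1-\theta)^{-1/2}$ in a large fixed dimension, and Ryoo \cite{R1} extended this to all Carnot groups. This order of $D$ cannot be improved, even for maps into Hilbert space \cite{ANT,R2}.

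Much less is known about the least $N$. For $\X=\R$ the condition is $N>1/\theta$ \cite{A}. For $\X=\R^n$ and $\theta$ close to $1$, one can take $N=n+1$, by David and Toro \cite{DT}. To our knowledge, the least $N$ had not been found for any nonabelian Carnot group and any $\theta$. We determine it for all of them, and for their discrete counterparts.

\begin{theorem}\label{main}
Let $(\X,d)$ be one of the following:
\begin{itemize}
\item[(a)] a Carnot group of homogeneous dimension $Q$, with its Carnot--Carath\'eodory distance;
\item[(b)] an infinite finitely generated group of polynomial growth of degree $Q$, with a word metric.
\end{itemize}
Let $\theta\in(0,1)$. Then (\ref{emb}) has a solution, for some $D$, if and only if
\begin{equation}\label{range}
N>Q/\theta.
\end{equation}
Suppose also that $\X$ is not abelian in case (a), and not virtually abelian in case (b). If $N\theta-Q\ge\mu>0$, then one can take $D\le C(1-\theta)^{-1/2}$, where $C$ depends only on $\X,N,\mu$.
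\end{theorem}

\noindent For the plane and the first Heisenberg group $\mathbb H^1$, the exact ranges include:
$$\R^2\to\R^3:\ \theta>2/3,\qquad \mathbb H^1\to\R^5:\ \theta>4/5,\qquad \mathbb H^1\to\R^9:\ \theta>4/9.$$
No snowflake of $\mathbb H^1$ embeds in $\R^4$. We record two consequences. The distortion in the first is of optimal order by \cite{R2}.

\begin{corollary}\label{balls}
Let $\X$ be as in (b) and not virtually abelian. Every ball of radius $R\ge2$ in $\X$ embeds in $\R^{Q+1}$ with bi-Lipschitz distortion at most $C\sqrt{\log R}$, where $C$ depends only on $\X$.
\end{corollary}

\begin{corollary}\label{qs}
A nonabelian Carnot group embeds quasisymmetrically in $\R^N$ if and only if $N\ge Q+1$. If this group is the punctured boundary of a rank one symmetric space $Y$, then $Y$ embeds quasi-isometrically in the real hyperbolic space of dimension $N+1$ if and only if $N\ge Q+1$. For the complex hyperbolic plane, the least such dimension is $6$.
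\end{corollary}

\medskip

\noindent These results rest on a ``stage'' construction. Let $G$ be a simply connected nilpotent Lie group of dimension $n$, with identity $o$. Fix a basis $X_1,\dots,X_n$ of left invariant fields, and integer weights $\nu_j\ge1$, such that $\{X_j:\nu_j\ge m\}$ spans the $m$-th term of the lower central series. Put $Q=\sum_j\nu_j$. An index $j$ is \emph{horizontal} if $\nu_j=1$. The horizontal fields, declared orthonormal, define the Carnot--Carath\'eodory distance $d$.

A \emph{frame} is a tuple $E=(E_1,\dots,E_n)$ of positive constant multiples of $X_1,\dots,X_n$. It is orthonormal for a left invariant Riemannian metric, with distance $d_E$ and balls $B_E$. We write $\nabla_Eu=(E_ju)_j$ and $\nabla^2_Eu=(E_jE_lu)_{j,l}$.

Let $k=N-n\ge1$. A smooth map $u:\Omega\to\R^N$ on an open set $\Omega\subset G$ is \emph{$E$-regular}, with constant $A$, if there is a smooth $\NN:\Omega\to\R^{N\times k}$ such that
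\begin{align}
& |u(p)-u(q)|\ge\min\{d_E(p,q),1\}\quad\mbox{for all } p,q\in\Omega,\label{reg1}\\
& \NN^T\NN=\mathrm{Id}_k,\qquad \NN^T\nabla_Eu=0,\qquad |\nabla_E^2u|\le A,\qquad |\nabla_E\NN|\le A.\label{reg2}
\end{align}
Note that (\ref{reg1}) gives $|(\nabla_Eu)\zeta|\ge|\zeta|$ for all $\zeta\in\R^n$. No upper bound on $\nabla_Eu$ is required. For $\tau\in(0,1)$ and $r\ge1$ we set
$$E(r)=(\tau r^{\nu_1}X_1,\dots,\tau r^{\nu_n}X_n),\qquad H_r(u)=\max_{\nu_j=1}\ \sup|E(r)_ju|.$$

\begin{theorem}\label{stage}
Let $N>n$ and $\mu>0$. There exist $A\ge1$ depending on $N$, and $L\ge3$, $K$, $\tau_0>0$ depending on $G,N,\mu$, with the following property. Let $\theta\in(0,1)$ satisfy $N\theta-Q\ge\mu$, and let $\tau\le\tau_0$ and $r\ge1$. Then $L^\theta\ge2$, and for every $E(Lr)$-regular $u$ on $\Omega$ there is an $E(r)$-regular $\tilde u$ such that
\begin{align}
& |\tilde u-L^\theta u|\le L^\theta/10,\label{st1}\\
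& \begin{array}{ll}
H_r(\tilde u)^2\le L^{2\theta-2}H_{Lr}(u)^2+K&\mbox{if } k\ge2,\\[1mm]
H_r(\tilde u)\le L^{\theta-1}H_{Lr}(u)+K&\mbox{if } k=1.
\end{array}\label{st2}
\end{align}
Both maps are regular with the same constant $A$. The domain of $\tilde u$ is an open subset of $\Omega$ containing every $p$ with $\bar B_{E(Lr)}(p,2)\subset\Omega$.
\end{theorem}

\noindent The separation of the stage from the iteration follows Lewicka's work \cite{L} on the Monge--Amp\`ere system, which builds on \cite{CHI}. There, each of the $k$ codimension directions contributes a further gain, while the bound on second derivatives stays at the level set by the first of them. A similar count holds here, with length as the quantity gained. A single step raises the curvature by a factor $\rho$ and lengthens one direction by up to a multiple of $\rho^k$, one factor for each normal direction. A stage raises the curvature by $L^\theta$ and must lengthen $X_j$ by $L^{\nu_j-\theta}$. This is possible when $Q-n\theta<k\theta$, which is (\ref{range}).

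As in \cite{L}, we use both Nash's spirals \cite{Na} and Kuiper's corrugations \cite{Ku}, with errors controlled by the second derivatives of the previous map and not by its gradient. This yields the sum of squares in (\ref{st2}). The idea of reaching the optimal distortion through perturbations orthogonal to the horizontal derivatives is Tao's \cite{T}. We avoid his Nash--Moser scheme by mollification, in the spirit of \cite{CDS}, but we mollify only the directions of the perturbation and never the map.

A new difficulty is that a non-horizontal direction has no global phase function. We therefore place the corrugations in disjoint thin slabs, much as Wilson \cite{W} places plugs in a flow, and then equalize the speed by an explicit version of Moser's reparametrization \cite{M}. We make no claim about general doubling spaces.

Section \ref{sec2} constructs the oscillatory profiles. Section \ref{sec3} proves Theorem \ref{stage}. Section \ref{sec4} iterates it and proves the necessity of (\ref{range}). The corollaries are derived in section \ref{sec5}.

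\subsection{Notation}
The \emph{twist} of a frame $F$ is $\tw F=\max_{j,l}|[F_j,F_l]|$, measured in the metric of $F$. We write $\zeta\cdot F=\sum_j\zeta_jF_j$. When an index $i$ is fixed, we split $\zeta=(y,t)$ with $t=\zeta_i$, and $y\cdot F=\sum_{j\ne i}y_jF_j$. The first basis vector of $\R^{1+k}=\R\times\R^k$ is $e_0$. In sections \ref{sec2} and \ref{sec3}, constants $C$ and those implicit in $O(\cdot)$ depend only on $N$.

\section{Preparatory statements}\label{sec2}

Near $p\in G$ we use the exponential chart $\zeta\mapsto p\exp(\zeta\cdot F)$ and the chart
$$\Phi_p(y,t)=p\exp(y\cdot F)\exp(tF_i),$$
in which $F_i=\partial_t$. By the Baker--Campbell--Hausdorff formula, the group law in exponential coordinates differs from addition by a polynomial whose coefficients tend to $0$ with $\tw F$. Fix a radius, and let $\tw F$ be small in terms of this radius and $n$. On balls of that radius both charts are then diffeomorphisms. The fields $F_j$ are arbitrarily $\mathcal C^3$-close to the coordinate fields, and the transition maps are arbitrarily $\mathcal C^3$-close to translations. The ratio of $d_F$ to the Euclidean distance is arbitrarily close to $1$. We use these facts freely.

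\begin{lemma}\label{moll}
Let $\phi$ be a standard mollifier supported in the unit ball of $\R^n$, and put $\bar f(p)=\int f(p\exp(\zeta\cdot F))\phi(\zeta)\,d\zeta$. If $\tw F$ is small and $|\nabla_Ff|\le a$ on $B_F(p,2)$, then
$$|\bar f-f|+|\nabla_F\bar f|+|\nabla_F^2\bar f|\le Ca\quad\mbox{at } p.$$
\end{lemma}
\begin{proof}
Lebesgue measure in exponential coordinates is a Haar measure. After a change of variables, the derivatives therefore fall on $\phi$. Apply this to $f-f(p)$, which is bounded by $2a$ on $B_F(p,2)$.
\end{proof}

\begin{lemma}\label{proj}
Let $P(W)$ be the orthogonal projection onto the span of the columns of $W\in\R^{N\times m}$. If $|W\zeta|\ge a|\zeta|$ for all $\zeta$, then the first two derivatives of $P$ at $W$ are bounded in terms of $a$ and $N$ only.
\end{lemma}
\begin{proof}
Write $W=OS$ with $O^TO=\mathrm{Id}$ and $S=(W^TW)^{1/2}\ge a\,\mathrm{Id}$. Then $P(W+V)=P(O+VS^{-1})$, and $P$ is smooth near the compact set of such $O$.
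\end{proof}

\noindent The next lemma is where each codimension direction contributes its own factor.

\begin{lemma}\label{curve}
For $\ell\ge1$ there is a smooth unit speed curve $c:\R\to\R^k$, together with smooth fields $R_2,\dots,R_k$ completing $c'$ to an orthonormal basis, such that $|c''|+\sum_j|R_j'|\le C$ and
$$|c(x)-c(x')|\ge C^{-1}\min\{|x-x'|,1\}\quad\mbox{whenever } |x-x'|\le\ell/2.$$
Moreover $|c|\le C\ell^{1/k}$ on $[0,\ell]$, and on all of $\R$ if $k\ge2$.
\end{lemma}
\begin{proof}
For $k=1$ take $c(x)=x$. For $k\ge2$, let $m$ be the least even integer with $m^k\ge2\ell$. The grid graph on $\{1,\dots,m\}^k$ contains a spanning $m\times m^{k-1}$ rectangular grid, so it has a Hamiltonian cycle. Round each corner of this cycle within distance $1/4$ of the vertex, always by the same smooth arc. Let $c$ be the periodic arclength parametrization of the result. Its period is at least $m^k/2\ge\ell$.

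Pieces coming from disjoint edges remain at distance at least $1/2$. Consecutive pieces have finitely many shapes up to congruence. This proves the bounds on $c$. Define $R_j$ on $\R$ by the parallel transport $R_j'=-\langle R_j,c''\rangle c'$.
\end{proof}

\noindent We now construct profiles on $G$ that oscillate along $F_i$ and vary slowly along the other fields.

\begin{lemma}\label{profile}
Fix $i$, $\ell\ge1$ and $\epsilon\in(0,1)$. Let $\tw F$ be small in terms of $N$, $\epsilon$ and an upper bound for $\ell$. There exist smooth $\beta,\sigma:G\to\R$ such that
$$\Gamma=(\beta,c\circ\sigma):G\to\R^{1+k},\qquad z=(z_1,z_2)=(1+F_i\beta,F_i\sigma)$$
have the following properties:
\begin{itemize}
\item[(i)] $|\Gamma|\le C\ell^{1/k}$. If $\nu_i=1$ and $k\ge2$, then $\beta=0$.
\item[(ii)] $z_1\ge0$, $\ \ell/C\le|z|\le C\ell$, and $|F_iz|\le C\ell^2$.
\item[(iii)] Every first or second derivative of $\beta$ or $\sigma$ along $F$ that involves some $F_j$ with $j\ne i$ is bounded by $\epsilon$.
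\item[(iv)] For all $p\in G$, $t\in\R$ and $s\ge1$,
$$\big|st\,e_0+\Gamma(p\exp(tF_i))-\Gamma(p)\big|\ge C^{-1}\big(s|t|+\min\{\ell|t|,1\}\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1. (A reduction)} In both constructions below, $|\beta|\le16$ and $z_1\ge0$. Then
$$x(t)=t+\beta(p\exp(tF_i))-\beta(p)$$
has the sign of $t$. So the first component of the vector in (iv) has modulus $(s-1)|t|+|x(t)|$, and $|x(t)|\ge|t|-32$. Since $|t|\le64\min\{\ell|t|,1\}$ for $|t|\le64$, property (iv) follows from
\begin{equation}\label{thick}
|x(t)|+\big|c(\sigma(p\exp(tF_i)))-c(\sigma(p))\big|\ge C^{-1}\min\{\ell|t|,1\}.
\end{equation}

\smallskip

{\bf 2. (Spirals)} Suppose $\nu_i=1$ and $k\ge2$. The covector dual to $F_i$ annihilates all brackets. Hence there is a homomorphism $\varphi:G\to\R$ with $F_j\varphi=\delta_{ij}$. Take $\beta=0$ and $\sigma=\ell\varphi$. Properties (i)--(iii) are immediate. Estimate (\ref{thick}) follows from Lemma \ref{curve} if $|t|\le1/2$, and from $x(t)=t$ otherwise.

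\smallskip

{\bf 3. (Disjoint slabs)} In all other cases, put $\hat F_i=F_i$ and $\hat F_j=\lambda F_j$ for $j\ne i$, with $\lambda\ge1$ to be chosen. Then $\tw\hat F\le\lambda^2\tw F$. We assume this is small enough for the charts of $\hat F$ on balls of radius $100$.

Let $\{p_\alpha\}$ be a maximal $1$-separated set for $d_{\hat F}$, and let $\Phi_\alpha=\Phi_{p_\alpha}$ be the charts of $\hat F$. A ball of radius $30$ contains at most $m_0=m_0(n)$ of these points. Put $\delta=1/(10m_0)$. We choose $t_\alpha\in[0,1]$ successively, so that the slabs
$$P_\alpha=\Phi_\alpha\big(\{|y|\le3,\ |t-t_\alpha|\le\delta\}\big)\subset B_{\hat F}(p_\alpha,5)$$
are pairwise disjoint. At most $m_0$ earlier slabs can interfere with $P_\alpha$. In the chart $\Phi_\alpha$, the coordinate $t$ on each of them ranges within an interval of length $3\delta$. The forbidden values of $t_\alpha$ thus have measure at most $5\delta m_0=1/2$, and the choice is possible.

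\smallskip

{\bf 4. (Corrugations)} Fix a smooth odd function $\psi$ supported in $(-\delta,\delta)$, with $0\le\psi\le1$ on $(-\delta,0)$ and $\psi=1$ on some subinterval. For $a\in[0,1)$ let
$$h_a(t)=\int_{-\infty}^t\frac{a\psi}{\sqrt{1-a^2\psi^2}}.$$
This function is nonnegative and supported in $(-\delta,\delta)$. The sine of the slope angle of its graph is $a\psi$. The curvature of the graph is therefore $|a\psi'|\le C$, uniformly in $a$.

The length of the graph over $[-\delta,\delta]$ increases from $2\delta$ to $\infty$ with $a$. Let $a_*$ be the value at which it equals $\ell$. Take a cut-off $0\le\chi\le1$, supported in $\{|y|<3\}$ and equal to $1$ on $\{|y|\le2\}$. Define a smooth function $h:G\to[0,\ell/2]$ by
$$h(\Phi_\alpha(y,t))=h_{a_*\chi(y)}(t-t_\alpha)\ \mbox{ on } P_\alpha,\qquad h=0\ \mbox{ outside the slabs},$$
and put $w=(1+(F_ih)^2)^{1/2}$.

Every $p$ equals $\Phi_\alpha(y,t)$ for some $\alpha$ and some $|(y,t)|\le2$. Hence the segment $p\exp([-4,4]F_i)$ crosses an entire slab with $\chi(y)=1$. The segment $p\exp([-8,8]F_i)$ meets at most $m_0$ slabs, each only once. Consequently,
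\begin{equation}\label{mass}
\ell\le\int_{-4}^4w(p\exp(tF_i))\,dt\le\int_{-8}^8w(p\exp(tF_i))\,dt\le C\ell.
\end{equation}

\smallskip

{\bf 5. (Equalizing the speed)} Fix an even cut-off $0\le\kappa\le1$, supported in $[-8,8]$ and equal to $1$ on $[-4,4]$. On each integral line of $F_i$, with flow parameter $t$, define
\begin{gather*}
\bar w=\kappa*w,\qquad g=\kappa*(1/\bar w),\\
b(t)=\iint\big(\mathbf 1_{\{t'<t\}}-\mathbf 1_{\{t''<t\}}\big)\frac{w(t')\kappa(t'-t'')}{\bar w(t'')}\,dt'\,dt''.
\end{gather*}
These formulas do not depend on the origin of $t$, so they define functions on $G$. The last integrand vanishes unless $|t''-t|\le8$. By differentiation and (\ref{mass}),
$$|b|\le16,\qquad 1+F_ib=wg,\qquad \frac1{C\ell}\le g\le\frac C\ell,\qquad |F_ig|\le\frac C\ell.$$
Thus $\Psi(p)=p\exp(b(p)F_i)$ is a diffeomorphism of $G$ preserving each line. Set
$$\beta=-b\circ\Psi^{-1},\qquad\sigma=h\circ\Psi^{-1}.$$
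In the charts, $b$ is an integral over a bounded range and $\Psi(y,t)=(y,t+b(y,t))$. So the first two derivatives of $\beta,\sigma$ along $\hat F$ are bounded by a constant $C_\ell\ge1$, which depends only on $N$ and an upper bound for $\ell$. The choice $\lambda=C_\ell/\epsilon$ gives (iii). Property (i) follows from Lemma \ref{curve}.

Along each line, $t\mapsto(t+\beta,\sigma)$ is the graph of $h$, reparametrized. Its velocity is $z=(T/g)\circ\Psi^{-1}$, where $T=(1,F_ih)/w$ is the unit tangent. The curvature bound reads $|F_iT|\le Cw$. Hence
$$|F_iz|\circ\Psi=\frac1{wg}\big|F_i(T/g)\big|\le C\ell^2,$$
and (ii) follows.

It remains to prove (\ref{thick}). The sine of the slope angle is a $C$-Lipschitz function of the abscissa. If $|x(t)|\ge1/(2C)$, there is nothing to prove. Otherwise the sine varies by at most $1/2$ along the arc in question, so the angle varies by at most $\pi/3$. The chord is then at least half of the arclength, which is at least $\ell|t|/C$. Since $\sigma$ takes values in $[0,\ell/2]$, Lemma \ref{curve} yields (\ref{thick}).
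\end{proof}

\section{A proof of Theorem \ref{stage}}\label{sec3}

A stage consists of $n$ applications of the following ``step''.

\begin{proposition}\label{step}
There exist $A,C_0\ge1$ and $\eta\in(0,1/10]$, depending only on $N$, with the following property. Fix $i$, and let $\rho>0$ and $1\le\ell\le(\eta\rho)^k$. Let $\tw E$ be small in terms of $N$ and an upper bound for $\rho$. Put
$$\tilde E_i=\frac{E_i}{\rho\ell},\qquad\tilde E_j=\frac{E_j}{\rho}\quad\mbox{for } j\ne i.$$
For every $E$-regular $u$ on $\Omega$ there is an $\tilde E$-regular $\tilde u$ on $\tilde\Omega=\{p:\bar B_E(p,1)\subset\Omega\}$, with the same constant $A$, such that $|\tilde u-C_0\rho u|\le C_0\rho/20$. For each horizontal $j$,
\begin{equation}\label{hor}
\begin{array}{ll}
|E_j\tilde u|^2\le(C_0\rho)^2\big(|E_ju|^2+C\ell^2\big)&\mbox{if } k\ge2,\\[1mm]
|E_j\tilde u|\le C_0\rho\big(|E_ju|+C\ell\big)&\mbox{if } k=1.
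\end{array}
\end{equation}
\end{proposition}

\begin{proof}
Put $\epsilon=A\eta$, and assume that $\epsilon$ is small in terms of $N$. No constant $C$ below depends on $A$ or $\eta$. These two numbers are fixed at the end of step 4.

\smallskip

{\bf 1. (Rescaling and the directions of the perturbation)} Let $F=E/\rho$ and $v=2\rho u$. Since $\eta\rho\ge1$, we have $A/\rho\le\epsilon$. By (\ref{reg1}) and (\ref{reg2}),
\begin{equation}\label{vb}
\begin{split}
&|v(p)-v(q)|\ge2\min\{d_F(p,q),\rho\},\qquad|(\nabla_Fv)\zeta|\ge2|\zeta|,\\
&|\nabla_F^2v|+|\nabla_F\NN|\le3A/\rho.
\end{split}
\end{equation}
Let $W=(W_1,\dots,W_n)$ and $\bar\NN$ be the mollifications of $\nabla_Fv$ and $\NN$ from Lemma \ref{moll}. They are defined within $d_F$-distance $\rho/2$ of $\tilde\Omega$, and there
\begin{equation}\label{Wb}
|W-\nabla_Fv|+|\nabla_FW|+|\nabla_F^2W|\le CA/\rho,\qquad|W\zeta|\ge|\zeta|.
\end{equation}
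The first estimate also holds with $\bar\NN,\NN$ in place of $W,\nabla_Fv$.

Let $\xi$ be the component of $W_i$ orthogonal to all $W_j$ with $j\ne i$. Write $\xi=W\zeta^*$ with $\zeta^*_i=1$, and put $s=|\xi|$. Then $1\le|\zeta^*|\le s$.

By Lemma \ref{proj}, the matrix $(\mathrm{Id}-P(W))\bar\NN$ is within $C\epsilon$ of $\NN$. Orthonormalize its columns, and prepend the column $\xi/s$. We obtain a field $\TT$ of $N\times(1+k)$ matrices with
\begin{equation}\label{orth}
\TT^T\TT=\mathrm{Id},\qquad\TT^TW_i=se_0,\qquad\TT^TW_j=0\quad\mbox{for } j\ne i.
\end{equation}
The projection onto the line of $\xi$ is $P(W)-P((W_j)_{j\ne i})$. Hence Lemma \ref{proj} and (\ref{Wb}) give the first estimate in
\begin{equation}\label{Tb}
|\nabla_F\TT|+|\nabla_F^2\TT|\le CA/\rho,\qquad|\nabla_Fs|\le C\epsilon s.
\end{equation}
The second follows from the identity $F_js=\langle\xi/s,(F_jW)\zeta^*\rangle$, which holds because $\zeta^*_i$ is constant and $\xi\perp W_l$ for $l\ne i$. None of these bounds involves the size of $W$.

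\smallskip

{\bf 2. (Adding the perturbation)} Take $\Gamma$ from Lemma \ref{profile}, with the present $F,\ell,\epsilon$, and define
$$\tilde v=v+\TT\Gamma.$$
By (i) there is $C_1=C_1(N)\ge1$ such that $|\Gamma|\le r/2$, where $r=C_1\eta\rho\ge1$. We require $C_1\eta\le1/10$. Then
\begin{equation}\label{small}
|\tilde v-v|\le\rho/20,\qquad(A/\rho)|\Gamma|\le C\epsilon.
\end{equation}
Using (iii), (\ref{Wb}) and (\ref{Tb}), we obtain
\begin{equation}\label{der}
F_i\tilde v=W_i+\TT F_i\Gamma+O(\epsilon),\qquad F_j\tilde v=W_j+O(\epsilon)\quad\mbox{for } j\ne i.
\end{equation}
Recall that $\tilde E_i=F_i/\ell$ and $\tilde E_j=F_j$ for $j\ne i$. By (ii), (iii) and $|c''|\le C$, the first two $\tilde E$-derivatives of $\sigma$ and $\Gamma$ are bounded by $C$. The product rule, with (\ref{vb}), (\ref{Tb}) and (\ref{small}), gives
\begin{equation}\label{hess}
|\nabla^2_{\tilde E}\tilde v|\le C.
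\end{equation}

\smallskip

{\bf 3. (Separation of points)} We claim that
\begin{equation}\label{sep}
|\tilde v(p)-\tilde v(q)|\ge C^{-1}\min\{d_{\tilde E}(p,q),1\}\quad\mbox{for all } p,q\in\tilde\Omega.
\end{equation}
If $d_F(p,q)\ge r$, the left side is at least $2r-r\ge1$, by (\ref{vb}).

Otherwise $q=p'\exp(tF_i)$ with $p'=p\exp(y\cdot F)$ and $|y|+|t|\le2r\le\rho/5$. Integrate along the path from $p$ through $p'$ to $q$. By (\ref{vb}), (\ref{Wb}) and $Ar/\rho\le C\epsilon$,
$$v(q)-v(p)=W(p)(y,t)+O\big(\epsilon(|y|+|t|)\big).$$
By (\ref{Tb}), (\ref{small}) and (iii),
$$(\TT\Gamma)(q)-(\TT\Gamma)(p)=\TT(p)\big(\Gamma(q)-\Gamma(p')\big)+O\big(\epsilon(|y|+|t|)\big).$$
Evaluate $W,\TT,s,\zeta^*$ at $p$, and put $\zeta=(y,t)-t\zeta^*$. Then $\zeta_i=0$ and $|\zeta|\ge|y|-s|t|$. The two main terms add up to
$$W\zeta+\TT\big(st\,e_0+\Gamma(q)-\Gamma(p')\big).$$
These summands are orthogonal, by (\ref{orth}). The first has length at least $|y|-s|t|$. By (iv), the second has length at least $C^{-1}(s|t|+\min\{\ell|t|,1\})$. Their sum therefore has length at least
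$$C^{-1}\big(|y|+|t|+\min\{\ell|t|,1\}\big).$$
For small $\epsilon$ this absorbs the errors. Since $d_{\tilde E}(p,q)\le|y|+\ell|t|$, the claim follows. In particular,
\begin{equation}\label{low}
|(\nabla_{\tilde E}\tilde v)\zeta|\ge|\zeta|/C\quad\mbox{for all }\zeta\in\R^n.
\end{equation}

\smallskip

{\bf 4. (The new normal frame)} Put $\omega=(s-1+z_1,z_2)$. By (\ref{orth}),
$$\TT^T(W_i+\TT F_i\Gamma)=\big(\omega_1,\ \omega_2c'(\sigma)\big).$$
Since $z_1\ge0$ and $s\ge1$, we have $|\omega|\ge\max\{|z|,s-1\}\ge(s+\ell)/C$. Also $|\nabla_{\tilde E}\omega|\le C(s+\ell)$, by (ii), (iii) and (\ref{Tb}).

Let $\NN^\#$ be the matrix with the $k$ orthonormal columns
$$\frac1{|\omega|}\TT\big(-\omega_2,\ \omega_1c'(\sigma)\big),\quad\TT\big(0,R_2(\sigma)\big),\quad\dots,\quad\TT\big(0,R_k(\sigma)\big).$$
The preceding bounds give $|\nabla_{\tilde E}\NN^\#|\le C$. The columns are orthogonal to the main terms in (\ref{der}), so $|(\NN^\#)^T\nabla_{\tilde E}\tilde v|\le C\epsilon$. By (\ref{low}), their projections onto the range of $\nabla_{\tilde E}\tilde v$ have length at most $C\epsilon$.

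We may therefore orthonormalize the columns of $(\mathrm{Id}-P(\nabla_{\tilde E}\tilde v))\NN^\#$. The result $\tilde\NN$ is an exact orthonormal normal frame of $\tilde v$. By (\ref{hess}), (\ref{low}) and Lemma \ref{proj}, it satisfies $|\nabla_{\tilde E}\tilde\NN|\le C$.

Let $C_2\ge1$ be the constant in (\ref{sep}). Put $\tilde u=C_2\tilde v$ and $C_0=2C_2$. Then $\tilde u$ is $\tilde E$-regular with a constant that depends only on $N$. We take $A$ to be this constant, and then fix $\eta$ so small that the requirements on $A\eta$ and $C_1\eta$ hold. The bound on $\tilde u-C_0\rho u$ follows from (\ref{small}).

\smallskip

{\bf 5. (Horizontal derivatives)} For every $j$ we have $|F_j(\TT\Gamma)|\le C\ell$. This gives (\ref{hor}) when $k=1$.

Let $k\ge2$ and $\nu_j=1$. Then $\langle W_j,\TT\Gamma\rangle$ vanishes identically. For $j\ne i$ this is (\ref{orth}). For $j=i$ it follows from (\ref{orth}) and $\beta=0$. Differentiating, we get
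$$\big|\langle W_j,F_j(\TT\Gamma)\rangle\big|=\big|\langle F_jW_j,\TT\Gamma\rangle\big|\le C\epsilon.$$
Since $|F_jv-W_j|\le C\epsilon$, it follows that $|\langle F_jv,F_j(\TT\Gamma)\rangle|\le C\ell$. Hence
$$|F_j\tilde v|^2\le|F_jv|^2+C\ell^2,$$
which gives (\ref{hor}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{stage}.} For $i=1,\dots,n$ define
$$\ell_i=C_0^nL^{\nu_i-\theta},\qquad\rho_i=C_0^{-1}L^{a_i},\qquad a_i=\frac1k\Big(\nu_i-\theta+\frac{N\theta-Q}n\Big).$$
Then $\ell_i\ge1$ and $\sum_ia_i=\theta$, so that
\begin{equation}\label{prod}
\prod_{i}(C_0\rho_i)=L^\theta,\qquad\ell_j\prod_i\rho_i=L^{\nu_j}.
\end{equation}
The condition $\ell_i\le(\eta\rho_i)^k$ reads $C_0^{N}\eta^{-k}\le L^{(N\theta-Q)/n}$. We fix $L\ge3$ with $L^{\mu/n}\ge C_0^N\eta^{-k}$. Then $\rho_i\ge10$ and $L^\theta\ge2$. All $\rho_i$ and $\ell_i$ are bounded independently of $\theta$.

The bracket $[X_j,X_l]$ is a combination of fields of weight at least $\nu_j+\nu_l$. Hence $\tw E(r)\le C_G\tau$ for all $r\ge1$, with $C_G$ depending only on $G$ and its basis.

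Starting from $E(Lr)$ and $u$, apply Proposition \ref{step} with the data $(i,\rho_i,\ell_i)$, for $i=1,\dots,n$ in turn. Each intermediate frame arises from $E(Lr)$ by dividing its vectors by factors in $[1,L^{n}]$. Its twist is therefore as small as required once $\tau_0$ is small. By (\ref{prod}), the last frame is $E(r)$.

The losses of domain and the relative displacements are bounded by geometric series with ratio $1/10$. This gives the assertion on the domain, and (\ref{st1}).

Finally, let $j$ be horizontal, and rewrite (\ref{hor}) in terms of $\tilde E_j\tilde u$. The factor $C_0\rho$ becomes $C_0$ in each step with $i\ne j$, and $C_0/\ell_j$ in the step $i=j$. The product of these factors is $C_0^n/\ell_j=L^{\theta-1}$. The additive terms are bounded in terms of $G,N,L$. This proves (\ref{st2}). \qed

\section{A proof of Theorem \ref{main}}\label{sec4}

In this section, constants $C$ may depend on $\X,N,\mu$, but not on $\theta$. In steps 1--3 we assume $N\theta-Q\ge\mu$, which implies $N>n$.

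\smallskip

{\bf 1. (Iterating the stages)} In case (a), let $G=\X$ with a graded basis, and let $r_0=1$.

In case (b), by the theorems of Gromov \cite{Gr} and Malcev, $\X$ has a finite index subgroup $\Lambda$ that is a cocompact lattice in a simply connected nilpotent Lie group $G$. The degree of growth is $Q=\sum_j\nu_j$ \cite{Gu}. Write $\X$ as a disjoint union of finitely many cosets $\Lambda\gamma_l$, and choose points $p_l\in G$ in distinct cosets $\Lambda p_l$. The map $\gamma\gamma_l\mapsto\gamma p_l$, for $\gamma\in\Lambda$, is an injective quasi-isometry onto an $r_0$-separated subset of $(G,d)$, for some $r_0>0$. It is therefore bi-Lipschitz onto its image.

Fix $\tau\le\tau_0$ so small that $d_{E(1)}(p,q)<1$ implies $d(p,q)<r_0$, and that the chart estimates of section \ref{sec2} hold at radius $10$ for all $E(r)$. For an integer $M\ge1$ define
$$u_M\big(\exp(\zeta\cdot E(L^M))\big)=(2\zeta,0)\in\R^n\times\R^k\quad\mbox{on } B_{E(L^M)}(o,5).$$
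For small $\tau$ this map is $E(L^M)$-regular, with a constant normal frame, and $H_{L^M}(u_M)\le3$.

Theorem \ref{stage} now yields $E(L^m)$-regular maps $u_m$ for $m=M-1,\dots,0$. Since $2\sum_{j\ge0}L^{-j}\le3$, all of them are defined on $B_{E(L^M)}(o,1)$. Summing (\ref{st1}), we get
\begin{equation}\label{close}
|u_0-L^{m\theta}u_m|\le L^{m\theta}/5.
\end{equation}
Since $1-L^{\theta-1}\ge(1-\theta)/2$, estimate (\ref{st2}) gives $H_{L^m}(u_m)\le H$ for all $m$, where
$$H=C(1-\theta)^{-1/2}\ \mbox{ if } k\ge2,\qquad H=C(1-\theta)^{-1}\ \mbox{ if } k=1.$$

\smallskip

{\bf 2. (The two-sided bound)} We use Guivarc'h's estimate \cite{Gu}:
$$d\big(o,\exp(\zeta\cdot X)\big)\le C\big(1+\max_j|\zeta_j|^{1/\nu_j}\big).$$
It shows that, for $r\ge1$, the inequality $d_{E(r)}(p,q)<1$ implies $d(p,q)\le Cr$. Comparing lengths of horizontal curves, we also have $d_{E(r)}\le d/(\tau r)$.

Let $p,q$ lie in the $d$-ball of radius $\tau L^M/4$ about $o$, with $d(p,q)\ge r_0$. Let $m\in\{0,\dots,M\}$ be the largest index for which $d_{E(L^m)}(p,q)\ge1$. It exists by the choice of $\tau$, and $m<M$. Thus
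$$\tau L^m\le d(p,q)\le CL^{m+1}.$$
By (\ref{reg1}), $|u_m(p)-u_m(q)|\ge1$. A horizontal geodesic from $p$ to $q$ stays in $B_{E(L^M)}(o,1)$. Integrating along it gives
$$|u_m(p)-u_m(q)|\le\sqrt n\,H\,\frac{d(p,q)}{\tau L^m}\le CH.$$
Together with (\ref{close}), these bounds yield
\begin{equation}\label{two}
C^{-1}d(p,q)^\theta\le|u_0(p)-u_0(q)|\le CH\,d(p,q)^\theta,
\end{equation}
with constants independent of $M$.

\smallskip

{\bf 3. (Passing to the limit)} In case (b), restrict $u_0$ to the image of $\X$, subtract its value at a base point, and let $M\to\infty$ along a diagonal subsequence.

In case (a), let $\delta_t$ denote the dilations of $G$, and consider the maps
$$p\mapsto L^{-M\theta/2}\big(u_0(\delta_{L^{M/2}}p)-u_0(o)\big).$$
They satisfy (\ref{two}) on balls that exhaust $G$, for all pairs with $d(p,q)\ge L^{-M/2}$. A subsequence converges on a countable dense set, and the limit extends to $G$ by continuity.

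In both cases, a constant multiple of the limit solves (\ref{emb}) with $D\le CH$. Under the additional hypothesis of the theorem, $G$ is nonabelian. Then $N>Q\ge n+1$, so $k\ge2$ and $D\le C(1-\theta)^{-1/2}$.

\smallskip

{\bf 4. (Necessity)} Let $f$ solve (\ref{emb}) in case (a). The $Q/\theta$-dimensional Hausdorff measure of $(\X,d^\theta)$ is positive. Hence $N\ge Q/\theta$.

If equality holds, the closed set $f(\X)$ has positive Lebesgue measure. By Fubini's theorem, it meets some line in a set of positive length. Near a density point of that set we find, for every $m$, points $x_0,\dots,x_m\in f(\X)$ with $x_0\ne x_m$ and $|x_j-x_{j-1}|\le2|x_m-x_0|/m$. The triangle inequality for $d$, applied to their preimages, gives
$$\big(|x_m-x_0|/D\big)^{1/\theta}\le m\big(2|x_m-x_0|/m\big)^{1/\theta}.$$
This is false for large $m$, because $\theta<1$. Therefore $N>Q/\theta$.

In case (b), Pansu's theorem \cite{P1} states that the rescaled spaces $(\Lambda,d/R)$ converge, in the pointed Gromov--Hausdorff sense, to a Carnot group of homogeneous dimension $Q$. Here $d$ is a word metric on $\Lambda$, and the limit distance is bi-Lipschitz to the Carnot--Carath\'eodory one. A subsequence of the maps $R^{-\theta}(f-f(o))$ converges to a bi-Lipschitz embedding of the snowflaked limit. So case (a) applies. \qed

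\section{Proofs of Corollaries \ref{balls} and \ref{qs}}\label{sec5}

\noindent{\bf Proof of Corollary \ref{balls}.} Apply Theorem \ref{main} with $N=Q+1$ and $1-\theta=(2Q+2+\log R)^{-1}$, so that $N\theta-Q\ge1/2$. On a ball of radius $R$ in a word metric we have $d^\theta\le d\le e\,d^\theta$. The claim follows. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{qs}.} Solutions of (\ref{emb}) are quasisymmetric, so $N=Q+1$ suffices.

Conversely, suppose that $f:G\to\R^Q$ is a quasisymmetric embedding. By Pansu \cite{P2}, every quasisymmetric image of $G$ has Hausdorff dimension at least $Q$. Porous subsets of $\R^Q$ have smaller dimension, so $f(G)$ is not porous. Thus there are balls $B(f(p_j),r_j)$ in which every point lies within $r_j/j^2$ of $f(G)$.

Fix $p_*\ne o$, and choose $t_j>0$ so that the maps
$$f_j(p)=\frac j{r_j}\big(f(p_j\,\delta_{t_j}p)-f(p_j)\big)$$
satisfy $|f_j(p_*)|=1$. These maps send $o$ to $0$ and are quasisymmetric with a common distortion function. Hence they are uniformly proper, and a subsequence converges locally uniformly to a quasisymmetric embedding \cite[Chapter 10]{H}. The image of $f_j$ is $1/j$-dense in $B(0,j)$, so the limit maps $G$ onto $\R^Q$. This is impossible, since $G$ has topological dimension $n<Q$.

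For the second assertion, write $Y=G\times(0,\infty)$ in horospherical coordinates. After normalization, and up to an additive constant, the distance between $(p,t)$ and $(q,t')$ is
$$\log\frac{(d(p,q)+\max\{t,t'\})^2}{tt'}.$$
The same formula holds in the half-space model of real hyperbolic space. If $f$ solves (\ref{emb}), then $(p,t)\mapsto(f(p),t^\theta)$ is therefore a quasi-isometric embedding.

Conversely, a quasi-isometric embedding of $Y$ extends to the boundary. After composing with an isometry, we may assume that it preserves the point at infinity. It then induces a quasisymmetric embedding $G\to\R^N$ \cite{BS}, \cite[Chapter 5]{BuS}, and so $N\ge Q+1$. For the complex hyperbolic plane, $Q=4$. \qed

\begin{thebibliography}{99}

\bibitem{A} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983).

\bibitem{ANT} T. Austin, A. Naor and R. Tessera, \emph{Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces}, Groups Geom. Dyn. 7 (2013).

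\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{BuS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, EMS, 2007.

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{$C^{1,\frac13-}$ very weak solutions to the two dimensional Monge--Amp\`ere equation}, arXiv preprint (2023).

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symp. 7, Springer, 2012.

\bibitem{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999).

\bibitem{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{Gu} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).

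\bibitem{H} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{Ku} N. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).

\bibitem{L} M. Lewicka, \emph{The Monge--Amp\`ere system in dimension two: a further regularity improvement}, arXiv preprint (2024).

\bibitem{M} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem{NN} A. Naor and O. Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{P1} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem{P2} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Math. 14 (1989).

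\bibitem{P3} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem{R1} S.-Y. Ryoo, \emph{Embedding snowflakes of Carnot groups into bounded dimensional Euclidean spaces with optimal distortion}, Pacific J. Math. 319 (2022).

\bibitem{R2} S.-Y. Ryoo, \emph{Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces}, arXiv preprint (2022).

\bibitem{S} S. Semmes, \emph{On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights}, Rev. Mat. Iberoam. 12 (1996).

\bibitem{T} T. Tao, \emph{Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{W} F. W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. 84 (1966).

\end{thebibliography}
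\end{document}
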